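\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\seq}[1]{\langle #1\rangle}
\newcommand{\cn}{\mathfrak{n}}
\newcommand{\cd}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Inverse scattering with $L^2$ magnetic potentials]{Fixed frequency inverse scattering with $L^2$ magnetic and $L^1$ electric potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

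\begin{abstract}
We prove that, in every dimension $n\ge3$, the near field operator, the far field pattern or the Dirichlet to Neumann map at one frequency determines the magnetic field of a compactly supported magnetic potential $A\in L^2$. The electric potential may be any compactly supported $q\in L^1$ whose negative and imaginary parts are in the Kato class. It is determined too, as soon as either exponent is increased by an arbitrarily small amount. Both exponents are sharp, since uniqueness fails in weak $L^2$ and in weak $L^1$. The proof rests on a Carleman estimate that holds after a subspace of small relative dimension is removed.
\end{abstract}
\maketitle

\section{Introduction and main results}
\subsection{Introduction}
We study how singular the coefficients of a magnetic Schr\"odinger operator may be if they are to be recovered from measurements at one frequency. Let $n\ge3$, let $A$ be a real vector field and $q$ a complex function on $\R^n$, both compactly supported in an open ball $B$. The operator
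\begin{equation}\label{H}
\h_{A,q}:=-(\nabla+iA)^2+q
\end{equation}
is defined through the form
\begin{equation}\label{form}
h_{A,q}(u,v):=\int_{\R^n}\big(D_Au\cdot\overline{D_Av}+q\,u\bar v\big)\,dx,\qquad D:=-i\nabla,\quad D_A:=D+A.
\end{equation}
For $q\ge0$ this form is finite on test functions exactly when $A\in L^2$ and $q\in L^1$. These are the hypotheses of the classical direct theory \cite{LS,Simon}.

Fix $k>0$. An incident wave $v$ generates a total field $u=v+u^s$, which solves $\h_{A,q}u=k^2u$ away from the sources of $v$. The scattered field $u^s$ solves the Helmholtz equation outside the supports and is radiating, that is, $\p_{|x|}u^s-iku^s=o(|x|^{(1-n)/2})$. In the near field setting, $v=\Phi(\cdot,x')$ is the radiating fundamental solution with pole $x'\in\p B$, and the data is the operator
$$
\mathcal N_{A,q}f(x):=\int_{\p B}u^s(x,x')f(x')\,ds(x'),\qquad x\in\p B,\quad f\in L^2(\p B).
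$$
In the far field setting, $v=e^{ikx\cdot\omega}$ with $\omega\in\s^{n-1}$, and the data is the function $u^\infty_{A,q}$ in the expansion
$$
u^s(x,\omega)=|x|^{(1-n)/2}e^{ik|x|}\big(u^\infty_{A,q}(x/|x|,\omega)+o(1)\big).
$$
Adding to $A$ the gradient of a function supported in $B$ changes neither set of data. The unknowns are therefore the distribution $\curl A=(\p_ja_l-\p_la_j)_{j,l}$ and the function $q$.

For $A=0$, uniqueness goes back to Sylvester and Uhlmann \cite{SU}, Nachman \cite{Na} and Novikov \cite{No}. It was extended to $q\in L^p$, $p>n/2$, by Jerison and Kenig (see \cite{Ch}) and to $q\in L^{n/2}$ by Lavine and Nachman (see \cite{DKS}). For $A\neq0$ it was proved by Sun \cite{Sun} for small fields, in \cite{NSU,ER} for smooth coefficients, and by Krupchyk and Uhlmann \cite{KU} for $A,q\in L^\infty$. Haberman \cite{Ha} reached unbounded magnetic potentials in dimension three, with $A$ small in $W^{s,3}$, $s>0$, and $q\in W^{-1,3}$. Logarithmic stability is known for boundary data \cite{Tzou,CP}. Bellassoued, Haddar and Labidi \cite{BHL} proved it for near and far field data when $n=3$, $A\in W^{2,\infty}$ and $q\in L^\infty$ obey suitable a priori bounds. Their setting is our starting point.

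On the Lebesgue scale these results stop at or before the pair $A\in L^n$, $q\in L^{n/2}$. This pair is invariant under scaling. Below it the form \eqref{form} need not be bounded on $H^1$, and unique continuation fails for general lower order terms \cite{KT}, so that Carleman estimates are not available to construct complex geometric optics (CGO) solutions. To our knowledge, for $n\ge3$ no uniqueness theorem was known in any Lebesgue class below this pair, even when $A=0$. In the plane, where $L^1$ is the scale invariant space, the case $A=0$, $q\in L^p$, $p>1$, was settled recently in \cite{CW,Fe}.

The work closest to ours in method is that of Chen, Jiang, Liu and Tao, who proved uniqueness for uniformly elliptic conductivities in $W^{1,n}$ \cite{CJLT1} and then in $W^{1,2}$ \cite{CJLT2}. They superpose harmonic exponentials of frequency $\tau$, impose $o(\tau^{n-2})$ linear conditions on the superposition so that it can be corrected to a solution, and conclude by taking a trace. We use the same scheme. A magnetic potential, however, is not a small perturbation of the Laplacian even after so few conditions are imposed, and the equations considered here have no formulation in $H^1$.

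\subsection{Main uniqueness results}
A function $V$ belongs to the Kato class $\mathcal K_n$ if
$$
\lim_{\delta\to0}\ \sup_x\int_{|x-x'|<\delta}|x-x'|^{2-n}|V(x')|\,dx'=0.
$$
This class contains $L^p$ for all $p>n/2$. We call a compactly supported pair $(A,q)$ \emph{admissible} if
$$
A\in L^2(\R^n,\R^n),\qquad q\in L^1(\R^n,\C),\qquad (\Re q)_-+|\Im q|\in\mathcal K_n.
$$
For the scattering problems we also ask that $\Im q\le0$, which is the absorbing sign for \eqref{H}. No smallness, no differentiability and no condition on $\operatorname{div}A$ is required.

\begin{theorem}\label{T1}
Let $n\ge3$, $k>0$, and let $(A_j,q_j)$, $j=1,2$, be admissible pairs supported in $B$, with $\Im q_j\le0$. If $\mathcal N_{A_1,q_1}=\mathcal N_{A_2,q_2}$, then
$$
\curl A_1=\curl A_2.
$$
Moreover $q_1=q_2$, provided that
\begin{equation}\label{extra}
q_1-q_2\in L^p\ \text{ for some }p>1,\qquad\text{or}\qquad A_1\in L^r\ \text{ for some }r>2.
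\end{equation}
\end{theorem}

\begin{theorem}\label{T2}
Theorem \ref{T1} remains true if the equality of the near field operators is replaced by $u^\infty_{A_1,q_1}=u^\infty_{A_2,q_2}$ on $\s^{n-1}\times\s^{n-1}$.
\end{theorem}

The same holds for boundary measurements. The Dirichlet to Neumann map $\Lambda_{A,q}$ is understood in the weak sense recalled in Section \ref{S4}, and the coefficients may be singular up to the boundary.

\begin{theorem}\label{T3}
Let $\Omega\subset\R^n$, $n\ge3$, be any bounded open set and let $k\ge0$. Let $(A_j,q_j)$, $j=1,2$, be admissible pairs vanishing outside $\Omega$, for which $k^2$ is not a Dirichlet eigenvalue in $\Omega$. If $\Lambda_{A_1,q_1}=\Lambda_{A_2,q_2}$, then $\curl A_1=\curl A_2$. If \eqref{extra} holds, then also $q_1=q_2$.
\end{theorem}

Since \eqref{extra} is automatic when $A_1=0$, we obtain in particular the following.

\begin{corollary}
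Let $n\ge3$. A compactly supported real potential $q\in L^1(\R^n)$ that is bounded from below is determined, among all such potentials, by the far field pattern of $-\Delta+q$ at one frequency.
\end{corollary}

The exponents $2$ and $1$ cannot be lowered. In the next statement the operators are again those associated with the form \eqref{form} on its maximal domain.

\begin{theorem}\label{T4}
There are a real vector field $A_*\in L^{2,\infty}(\R^n)$ and a function $0\le q_*\in L^{1,\infty}(\R^n)$, supported in $\{1/2\le|x|\le3/4\}$ and smooth off the sphere $|x|=1/2$, with the following property. Let $A'$ (real) and $q'\ge0$ be smooth and supported in $\{|x|<1/2\}$. Then each of $\h_{A_*+A',q'}$ and $\h_{A',q_*+q'}$ is the orthogonal sum of an operator in $L^2(|x|<1/2)$ and an operator in $L^2(|x|>1/2)$, and the second summand does not depend on $(A',q')$.
\end{theorem}

Thus no exterior measurement detects $(A',q')$, although $A_*\in L^r$ for all $r<2$ and $q_*\in L^p$ for all $p<1$. Together these theorems decide uniqueness for $A\in L^r$ and $0\le q\in L^p$ for all $r$ and $p$, with one exception: at $(r,p)=(2,1)$ we recover the magnetic field, but we do not know whether $q$ is determined. We claim no modulus of continuity, and we do not cover distributional potentials or negative parts in $L^{n/2}\setminus\mathcal K_n$.

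The exponents come from the characteristic set of $e^{-\tau x_1}\Delta e^{\tau x_1}$, which has codimension two and area of order $\tau^{n-2}$. If dimensions are counted in units of $\tau^{n-2}$, the problem scales like a planar one, where $L^2\times L^1$ is critical. To exploit this, we first replace the operator by a bounded function of it, whose kernel is controlled by the diamagnetic inequality. We then prove a Carleman estimate on a subspace of codimension $\varepsilon\tau^{n-2}$. It uses a convexified weight, as in \cite{KU,CR}, and the key point is that Cwikel's estimate \cite{Cw} holds uniformly in the convexification parameter. Finally we correct superpositions of CGO approximations whose amplitudes depend only measurably on the direction.

The paper is arranged as follows. Section \ref{S2} treats the direct problem. In Section \ref{S3} we construct the CGO solutions and prove Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are deduced in Section \ref{S4}, and Theorem \ref{T4} is proved in Section \ref{S5}. Two technical lemmas are proved in the appendices.

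\section{The direct problem for singular potentials}\label{S2}
We write $\norm{\cdot}$ and $\seq{\cdot,\cdot}$ for the norm and inner product of $L^2$, and $B_\rho:=\{|x|<\rho\}$. Let $(A,q)$ be admissible, $q^+:=(\Re q)_+$, $q^\flat:=q-q^+$, and
$$
V=V_{A,q}:=\{u\in L^2(\R^n):\ D_Au\in L^2,\ (q^+)^{1/2}u\in L^2\}.
$$
We use the following classical facts \cite{Simon,LS}. The space $C_0^\infty$ is dense in the Hilbert space $V$. Every $u\in V$ satisfies $|\nabla|u||\le|D_Au|$. The semigroup of $\h_{A,q^+}$ is pointwise dominated by the free heat semigroup, so that for $\mu>0$ the kernel of $(\h_{A,q^+}+\mu)^{-1}$ is bounded in modulus by that of $(-\Delta+\mu)^{-1}$. Also, functions in $\mathcal K_n$ are infinitesimally form bounded with respect to $-\Delta$ \cite{AS}. Hence $h_{A,q}$ is closed and sectorial on $V$. Note that $V\cap L^\infty=H^1\cap L^\infty$ does not depend on $(A,q)$.

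\begin{lemma}\label{Lres}
For large $\tau$, the operator $(\h_{A,q}+2\tau^2)^{-1}$ has an integral kernel bounded by $C\gamma(x-x')$, where $\gamma(x):=|x|^{2-n}e^{-5\tau|x|/4}$.
\end{lemma}
\begin{proof}
The kernel of $R^+:=(\h_{A,q^+}+2\tau^2)^{-1}$ is bounded by $\Gamma(x-x')$, where $\Gamma(x):=C|x|^{2-n}e^{-4\tau|x|/3}$. By the triangle inequality,
\begin{multline*}
\int\Gamma(x-z)|q^\flat(z)|\gamma(z-x')\,dz\\
\le C\gamma(x-x')\int e^{-\tau|x-z|/12}|q^\flat(z)|\big(|x-z|^{2-n}+|z-x'|^{2-n}\big)\,dz.
\end{multline*}
Since $q^\flat\in\mathcal K_n\cap L^1$, the last integral tends to zero as $\tau\to\infty$, uniformly in $x$ and $x'$. It remains to sum the Neumann series $\sum_jR^+(-q^\flat R^+)^j$.
\end{proof}

Throughout the paper,
$$
\kappa(x):=|x|^{1-n}e^{-|x|/5},\qquad\kappa_\tau(x):=\tau^n\kappa(\tau x).
$$
The convolution powers $\kappa^{*l}$ decay exponentially, and $\kappa^{*n}\in L^2$ by Young's inequality. Therefore, for fixed $\delta>0$ and $1\le l\le n$,
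\begin{equation}\label{kappa}
\norm{\kappa_\tau^{*n}}\le C\tau^{n/2},\qquad\norm{\kappa^{*l}_\tau\one_{|x|\ge\delta}}\le Ce^{-c\tau}.
\end{equation}

We say that $u$ \emph{solves} $\h_{A,q}u=k^2u$ in an open set $\mathcal O$ if $\chi u\in V$ and $h_{A,q}(u,\chi)=k^2\seq{u,\chi}$ for all $\chi\in C_0^\infty(\mathcal O)$. By density, the equation can then be tested against any element of $V$ with compact support in $\mathcal O$.

\begin{lemma}\label{Lbdd}
Every solution belongs locally to $H^1\cap L^\infty$.
\end{lemma}
\begin{proof}
Let $\chi\in C_0^\infty(\mathcal O)$ equal $1$ near a given point, let $R:=(\h_{A,q}+2\tau^2)^{-1}$ with $\tau$ large and fixed, and let $\mu:=2\tau^2+k^2$. Then $\chi u=\mu R(\chi u)+Rf$, where $f=2D\chi\cdot D_Au-(\Delta\chi)u\in L^2$ vanishes near the point. Iterating, we get $\chi u=(\mu R)^n\chi u+\sum_{l<n}(\mu R)^lRf$. All terms are bounded near the point, by Lemma \ref{Lres} and \eqref{kappa}.
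\end{proof}

After a translation and a dilation, we assume from now on that the potentials in Theorems \ref{T1}--\ref{T3} are compactly supported in $B_1$, that $B=B_{\rho_0}$ with $\rho_0>1$, and that $\overline\Omega\subset B_1$. We cannot appeal to unique continuation, so the total field may not be unique inside $B_1$. The measurements are nevertheless well defined.

\begin{proposition}\label{Pdir}
Let $k>0$ and $\Im q\le0$, and let $v$ solve the Helmholtz equation near $\overline{B_1}$. There is a solution of $\h_{A,q}u=k^2u$ near $\overline{B_1}$ such that $u-v$ extends to a radiating solution of the Helmholtz equation in $|x|\ge1$. This radiating solution, denoted by $\mathcal M_{A,q}v$, is unique and depends linearly and continuously on $v\in C^1(\overline{B_1})$.
\end{proposition}
\begin{proof}
Let $V(B_1)$ be the space of restrictions to $B_1$ of elements of $V$. These are $H^1$ functions near $\p B_1$. A bounded subset of $V(B_1)$ is bounded in $W^{1,1}$ and in $L^{2n/(n-2)}$, so it is precompact in $L^2$. Let $\Lambda^+$ be the Dirichlet to Neumann map of radiating solutions in $|x|>1$. Up to a compact operator $-\Lambda^+$ is nonnegative, and $\Im\int_{\p B_1}\Lambda^+f\,\bar f>0$ for $f\ne0$ by Rellich's lemma \cite[Chapter 9]{McL}. We must find $u\in V(B_1)$ such that, for all $w\in V(B_1)$,
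$$
\int_{B_1}\big(D_Au\cdot\overline{D_Aw}+(q-k^2)u\bar w\big)-\int_{\p B_1}\Lambda^+u\,\bar w=\int_{\p B_1}(\p_\nu v-\Lambda^+v)\bar w.
$$
The Fredholm alternative applies. Taking imaginary parts shows that solutions of the homogeneous problem and of its adjoint vanish on $\p B_1$. The right hand side annihilates such functions. Hence a solution exists, and its trace on $\p B_1$ is unique and depends continuously on $v$.
\end{proof}

\section{Uniqueness analysis for near field data}\label{S3}
\subsection{An orthogonality identity}
Set $\tilde A:=A_1-A_2$ and $\tilde q:=q_1-q_2$. Let $u_1$ and $u_2$ solve
\begin{equation}\label{sols}
\h_{A_1,q_1}u_1=k^2u_1,\qquad\h_{A_2,\bar q_2}u_2=k^2u_2\qquad\text{in }B_2.
\end{equation}
By Lemma \ref{Lbdd} we may test each equation against the other solution. The difference of the two forms over $B_1$ is
$$
\mathcal Q(u_1,u_2):=\int_{B_1}\Big(\tilde A\cdot\big(\bar u_2\,D_{A_1}u_1+u_1\overline{D_{A_2}u_2}\big)+\tilde q\,u_1\bar u_2\Big)dx,
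$$
and Green's formula gives
\begin{equation}\label{green}
\mathcal Q(u_1,u_2)=\int_{\p B_1}(\bar u_2\,\p_\nu u_1-u_1\p_\nu\bar u_2)\,ds.
\end{equation}
For a spherical harmonic $Y$ of degree $l$, put $v_Y(x):=|x|^{1-n/2}J_{l+n/2-1}(k|x|)Y(x/|x|)$.

\begin{lemma}\label{Lorth}
If $\mathcal M_{A_1,q_1}v_Y=\mathcal M_{A_2,q_2}v_Y$ for all $Y$, then $\mathcal Q(u_1,u_2)=0$ for all solutions of \eqref{sols}. This is the case if $\mathcal N_{A_1,q_1}=\mathcal N_{A_2,q_2}$.
\end{lemma}
\begin{proof}
By expansion in spherical harmonics and continuity, $\mathcal M_{A_1,q_1}=\mathcal M_{A_2,q_2}$. In $1\le|x|<2$, Green's representation formula gives $u_1=v+u^s$, where $v$ solves the Helmholtz equation in $B_2$ and $u^s$ is radiating. Then $u^s=\mathcal M_{A_1,q_1}v=\mathcal M_{A_2,q_2}v$, so $u_1$ agrees in this annulus with a solution for $(A_2,q_2)$. For that solution the right hand side of \eqref{green} vanishes, by \eqref{green} applied to two equal pairs.

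The single layer potential with density $Y$ on $\p B$ is a nonzero multiple of $v_Y$ in $B$, since Hankel functions have no positive zeros. If the near field operators agree, the radiating solutions $\mathcal M_{A_j,q_j}v_Y$ thus agree on $\p B$. They then agree outside $B$, and in $|x|\ge1$ by analyticity.
\end{proof}

Theorem \ref{T1} is therefore a consequence of the next proposition, whose proof occupies the rest of the section.

\begin{proposition}\label{Pcore}
Let $k\ge0$ and let $(A_j,q_j)$, $j=1,2$, be admissible and supported in $B_1$. Assume that $\mathcal Q(u_1,u_2)=0$ for all solutions of \eqref{sols}. Then $\curl\tilde A=0$, and $\tilde q=0$ if \eqref{extra} holds.
\end{proposition}

\subsection{Counting singular values}
From now on $\tau$ is a large parameter, constants do not depend on $\tau$, and
$$
N:=\tau^{n-2}.
$$
An inequality is said to hold \emph{outside $j$ dimensions} if it holds on a closed subspace of codimension at most $j$. For a bounded operator $T$ between Hilbert spaces, $\cn(\lambda;T)$ is the least $j$ such that $\norm{Tg}\le\lambda\norm g$ outside $j$ dimensions. It is the rank of $\one_{(\lambda,\infty)}(|T|)$, and it satisfies
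\begin{gather*}
\cn(\lambda;T^*)=\cn(\lambda;T)\le\lambda^{-2}\norm T_{\HS}^2,\\
\max\big\{\cn(\lambda+\mu;T+T'),\ \cn(\lambda\mu;TT')\big\}\le\cn(\lambda;T)+\cn(\mu;T').
\end{gather*}
We also recall that $\norm{FT}_{\HS}\le\norm F\,\norm T_{\mathcal X\to L^\infty}$ if $F\in L^2$ and $T$ maps a Hilbert space $\mathcal X$ into $L^\infty$.

For a family $T=(T_\tau)$, acting between spaces that may depend on $\tau$, put
$$
\cd(\lambda;T):=\limsup_{\tau\to\infty}N^{-1}\cn(\lambda;T_\tau).
$$
We call $T$ \emph{tight} if $\cd(\lambda;T)\to0$ as $\lambda\to\infty$, and \emph{negligible} if $\cd(\lambda;T)=0$ for all $\lambda>0$. We write $T\equiv T'$ if $T-T'$ is negligible. These notions correspond to the sparsely unbounded and the zero distributed matrix sequences of \cite{GS}. The inequalities above give the following rules.
\begin{itemize}
\item Both classes are stable under sums, products and adjoints. The product of a tight and a negligible family, in either order, is negligible.
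\item If $\norm{Tg}\le C\sum_i\norm{T_ig}$ for finitely many tight (negligible) families $T_i$, then $T$ is tight (negligible).
\item (Approximation.) If for each $\varepsilon>0$ there is $T'\equiv T$ with $\cd(\varepsilon;T')\le\varepsilon$, then $T$ is negligible.
\end{itemize}

The next lemma is a version of Cwikel's estimate \cite{Cw}. We give the proof, which is his, because the uniformity of the constant is essential.

\begin{lemma}\label{Lcw}
Let $\Xi\ge1$ be a self-adjoint operator in a closed subspace of $L^2(\R^n)$, with
\begin{equation}\label{dens}
\norm{\one_{\Xi\le\mu}}^2_{L^2\to L^\infty}\le C_0N\mu^2\qquad\text{for all }\mu\ge1.
\end{equation}
Let $0<\sigma<1$. Then, with $C$ depending only on $C_0$ and $\sigma$,
$$
\cn(\lambda;F\,\Xi^{-\sigma})\le CN\int|F/\lambda|^{2/\sigma}dx,\qquad
\cn(\lambda;\Xi^{\sigma-1}F\,\Xi^{-\sigma})\le CN\lambda^{-2}\norm F^2.
$$
Here negative powers of $\Xi$ are extended by zero to the orthogonal complement.
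\end{lemma}
\begin{proof}
We may take $\lambda=1$. For $j\ge0$ let $E_j:=\one_{2^j\le\Xi<2^{j+1}}$, $F_j':=F\one_{|F|\le c2^{j\sigma}}$ and $F_j'':=F-F_j'$. For small $c=c(\sigma)$ we have $\sum_j2^{-2j\sigma}|F_j'|^2\le1/4$ pointwise. By the Cauchy--Schwarz inequality, $\sum_jF_j'\Xi^{-\sigma}E_j$ then has norm at most $1/2$. On the other hand,
$$
\Big\|\sum_jF''_j\,\Xi^{-\sigma}E_j\Big\|_{\HS}^2\le CN\sum_j2^{2j(1-\sigma)}\int_{|F|>c2^{j\sigma}}|F|^2\le CN\int|F|^{2/\sigma}.
$$
This proves the first bound. The second follows by factoring $|F|=|F|^{1-\sigma}|F|^\sigma$.
\end{proof}

Choose orthonormal coordinates $x=(t,y)\in\R\times\R^{n-1}$, with first basis vector $e_1$ and dual variables $\xi=(\xi_1,\xi')$. We use the same letter for a Fourier multiplier and its symbol. Put
$$
b:=|\xi'|-\tau,\qquad d:=(1+\xi_1^2+b^2)^{1/2},\qquad m:=\min(d,\tau),
$$
$$
\Pi:=\one_{d\le\tau/2},\qquad\Pi^\perp:=1-\Pi,\qquad\Pi':=\one_{|\xi'|\le2\tau},\qquad\Theta:=(-i,\xi'/|\xi'|).
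$$
Let $X^\sigma$ be the space $L^2$ with the norm $\norm g_\sigma:=\norm{m^\sigma g}$. This is a variant of the spaces of Haberman and Tataru \cite{HT}. The spaces $X^\sigma$ and $X^{-\sigma}$ are dual for the $L^2$ pairing. Since $m\ge1$ is $1$-Lipschitz, multiplication by a fixed function in $C_0^\infty(\R^n)$ or in $C_0^\infty(\R_t)$ is uniformly bounded on $X^\sigma$.

The set $\{d\le\mu,\ |\xi'|\le2\tau\}$ has measure at most $CN\mu^2$. So \eqref{dens} holds for $\Xi=d$ on $\Pi'L^2$, and for $0<\sigma<1$ we obtain
\begin{align}
\cn(\lambda;F\Pi:X^\sigma\to L^2)&\le CN\big(\norm F_{L^{2/\sigma}}/\lambda\big)^{2/\sigma},\label{C1}\\
\cn(\lambda;\Pi F\Pi:X^\sigma\to X^{\sigma-1})&\le CN\big(\norm F/\lambda\big)^2.\label{C2}
\end{align}
Moreover,
\begin{equation}\label{C3}
\tau^{\sigma-1}F_\tau\Pi:X^\sigma\to L^2\ \text{ is negligible if $F_\tau$ converges in $L^2$ as }\tau\to\infty.
\end{equation}
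Indeed, the square of the Hilbert--Schmidt norm of this operator is at most
$$
\tau^{2\sigma-2}\norm{F_\tau}^2\int_{d\le\tau/2}d^{-2\sigma}d\xi\le CN\norm{F_\tau}^2,
$$
while its norm is $O(\tau^{\sigma-1})$ if $F_\tau$ is a fixed bounded function. So \eqref{C3} follows by approximation.

\subsection{A Carleman estimate outside few dimensions}
In this subsection and the next, $(A,q)$ is one admissible pair, $0<s<1$, and we construct solutions of $\h_{A,q}u=0$ in $B_2$. The frequency will be included later by subtracting $k^2\one_{B_2}$ from $q$.

Let $Z:=D-i\tau e_1$, so that $Z^*=D+i\tau e_1$. The conjugated operator $P=e^{-\tau t}\h_{A,q}e^{\tau t}$ is defined by the form $\seq{(Z+A)u,(Z^*+A)v}+\int qu\bar v$ on $V$. On the diagonal, its real part is $\Re h_{A,q}(u,u)-\tau^2\norm u^2$. By the Lax--Milgram lemma we may define
$$
S:=2\tau^2(P+2\tau^2)^{-1}:L^2\to V,\qquad L:=\tau(1-S),
$$
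and we have
\begin{equation}\label{S}
\norm{(Z+A)Sg}\le C\tau\norm g,\qquad|S(x,x')|\le C\kappa_\tau(x-x').
\end{equation}
The second bound follows from Lemma \ref{Lres}, because $S=2\tau^2e^{-\tau t}(\h_{A,q}+2\tau^2)^{-1}e^{\tau t}$ on compactly supported functions. To justify this formula, replace $t$ by $\max(-j,\min(t,j))$. The conjugated forms remain uniformly coercive on $V$, and one lets $j\to\infty$.

Let $S_0$ and $L_0$ correspond to $A=0$, $q=0$. The symbol of $Z\cdot Z$ is
$$
p_0=|\xi|^2-\tau^2-2i\tau\xi_1=(b-i\xi_1)(|\xi'|+\tau+i\xi_1).
$$
So the symbol $\ell=\tau p_0/(p_0+2\tau^2)$ of $L_0$ satisfies
\begin{equation}\label{ell}
|\ell|\asymp\min(|b-i\xi_1|,\tau),\qquad\ell=b-i\xi_1+O(d^2/\tau)\ \text{ for }d\le\tau/2.
\end{equation}
The next lemma, proved in Appendix \ref{A}, says that the only part of the perturbation which is not negligible is
$$
K:=\tfrac12\,\Pi'(\Theta\cdot A+A\cdot\Theta)\Pi'.
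$$

\begin{lemma}\label{Lred}
\textup{(a)} $L\equiv L_0+\Pi K\Pi$ as families from $X^s$ to $X^{s-1}$.

\textup{(b)} The family $\tau^s\big(\tau^{-1}(Z+A)S-\Theta\Pi\big):X^s\to L^2$ is tight.
\end{lemma}

Fix $\eta\in C_0^\infty(B_3)$ with $0\le\eta\le1$ and $\eta=1$ on $B_2$.

\begin{proposition}\label{Pcarl}
For each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all large $\tau$,
$$
\norm w_{1-s}\le C_\varepsilon\big(\norm{L^*w}_{-s}+\norm{(1-\eta)w}_{-s}\big)
$$
outside $\varepsilon N$ dimensions.
\end{proposition}
\begin{proof}
Put $\sigma:=1-s$. It suffices to prove the estimate outside $3\varepsilon N$ dimensions.

\emph{Step 1: reduction to a weaker norm.} By \eqref{ell}, $\norm w_\sigma\le C(\norm{L_0^*w}_{-s}+\norm w_{-s})$. By Lemma \ref{Lred}, $L_0^*\equiv L^*-\Pi K^*\Pi$ from $X^\sigma$ to $X^{-s}$. Split $A$ into a bounded part and a part that is small in $L^2$. By \eqref{C2}, outside $\varepsilon N$ dimensions the small part and the negligible error together contribute at most $\frac12\norm w_\sigma$. The bounded part contributes at most $C_\varepsilon\norm w\le\frac14\norm w_\sigma+C_\varepsilon'\norm w_{-s}$. Thus, outside $\varepsilon N$ dimensions,
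\begin{equation}\label{st1}
\norm w_\sigma\le C\norm{L^*w}_{-s}+C_\varepsilon\norm w_{-s}.
\end{equation}

\emph{Step 2: the convexified model.} For $M\ge1$ let
$$
\Xi:=\big(-\p_t^2+(Mt-b)^2\big)^{1/2}\qquad\text{on }\Pi'L^2.
$$
For fixed $\xi'$, the operator $\Xi^2$ has the eigenvalues $(2j+1)M$, $j\ge0$. Its normalized eigenfunctions are $\psi_j=M^{1/4}h_j(\sqrt M\,t-b/\sqrt M)$, where $h_j$ are the Hermite functions. In polar coordinates,
$$
\int_{|\xi'|\le2\tau}\psi_j^2\,d\xi'\le CN\int_\R\psi_j^2\,db=CNM
$$
for every $t$, and at most $\mu^2/M$ eigenvalues of $\Xi^2$ are $\le\mu^2$. By the Cauchy--Schwarz inequality, \eqref{dens} holds \emph{with $C_0$ independent of $M$}.

Since $(\p_t-Mt+b)\psi_j=-\sqrt{(2j+2)M}\,\psi_{j+1}$, we have
$$
\norm{\Xi^\sigma v}\le2\norm{\Xi^{-s}(\p_t-Mt+b)v}.
$$
Split $A$ at the height $\sqrt M/16$. As $\Xi\ge\sqrt M$ and $|\Theta|=\sqrt2$, the lower part contributes to $\Xi^{-s}K^*\Xi^{-\sigma}$ an operator of norm at most $1/8$. The multiplier $\Theta$ commutes with $\Xi$. So by Lemma \ref{Lcw} the contribution of the upper part has norm at most $1/8$ outside
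$$
CN\int_{|A|>\sqrt M/16}|A|^2dx
$$
dimensions, with $C$ independent of $M$. Fix $M$ so that this number is at most $\varepsilon N$. Then, for smooth $v\in\Pi'L^2$ with compact support in $t$, outside $\varepsilon N$ dimensions,
\begin{equation}\label{st2}
\norm v\le\norm{\Xi^\sigma v}\le4\norm{\Xi^{-s}(\p_t-Mt+b+K^*)v}.
\end{equation}
For $\beta\in C_0^\infty(\R_t)$ the inequality $\norm{d^\vartheta\beta v}\le C_{M,\beta}\norm{\Xi^\vartheta v}$ is clear for $\vartheta=0,1$. By interpolation and duality,
\begin{equation}\label{comp}
\norm{\Xi^{-s}\beta v}\le C_{M,\beta}\norm{d^{-s}v}\le C_{M,\beta}\norm v_{-s},\qquad v\in\Pi'L^2.
\end{equation}

\emph{Step 3: return to $L^*$.} Let $\Pi_1:=\one_{d\le\sqrt\tau}$ and $w_1:=\Pi_1w$, so that $\norm{w-w_1}\le\tau^{-\sigma/2}\norm w_\sigma$. Take $\beta=1$ on $[-3,3]$ and apply \eqref{st2} to $v=e^{Mt^2/2}\beta w_1$. Since $K^*$ commutes with functions of $t$,
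$$
(\p_t-Mt+b+K^*)v=e^{Mt^2/2}\big(\beta\,(\p_t+b+K^*)w_1+\beta'w_1\big).
$$
Both $\beta'$ and $1-\beta$ vanish on the support of $\eta$. So \eqref{comp} gives, outside $\varepsilon N$ dimensions,
\begin{equation}\label{st3}
\norm w_{-s}\le C_\varepsilon\big(\norm{(\p_t+b+K^*)\Pi_1w}_{-s}+\norm{(1-\eta)w}_{-s}+\tau^{-\sigma/2}\norm w_\sigma\big).
\end{equation}
We claim that $(\p_t+b+K^*)\Pi_1\equiv\Pi_1L^*$ from $X^\sigma$ to $X^{-s}$. By \eqref{ell}, $(\p_t+b-L_0^*)\Pi_1$ has norm $O(\tau^{-1/2})$. By \eqref{C3}, $\Pi^\perp K^*\Pi\equiv0$. Also $\Pi K^*\Pi\equiv\Pi_1K^*\Pi_1$: for bounded $A$ the difference has norm $O(\tau^{-s/2}+\tau^{-\sigma/2})$, and the general case follows from \eqref{C2} by approximation. Hence $K^*\Pi_1\equiv\Pi_1K^*\Pi$, and Lemma \ref{Lred} proves the claim.

Consequently, for any $\delta>0$ and large $\tau$, the first norm on the right of \eqref{st3} is at most $\norm{L^*w}_{-s}+\delta\norm w_\sigma$ outside $\varepsilon N$ dimensions. Insert \eqref{st3} into \eqref{st1} and take $\delta$ small.
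\end{proof}

\subsection{Complex geometric optics solutions}
Define $\mathcal R:X^s\times X^s\to X^{s-1}$ by
$$
\mathcal R(g,f):=Lg-(1-\eta)f.
$$
Let $\mathcal Z^s$ be its kernel, and let $J:\mathcal Z^s\to X^s$ be the map $(g,f)\mapsto g$. If $(g,f)\in\mathcal Z^s$, then $g=Sg$ in $B_2$. Since $PSg=2\tau^2(g-Sg)$, the function $u=e^{\tau t}g$ solves $\h_{A,q}u=0$ in $B_2$.

We regard $\theta\in\s^{n-2}$ as a unit vector of $\R^n$ orthogonal to $e_1$, and set $\zeta:=\theta-ie_1$. For a function $a(x,\theta)$ define
$$
(U_ac)(x):=N^{1/2}\int_{\s^{n-2}}e^{i\tau\theta\cdot x}a(x,\theta)\,c(\theta)\,d\theta,\qquad c\in L^2(\s^{n-2}).
$$
As an operator into $L^2$, it satisfies $\norm{U_a}_{\HS}=N^{1/2}\norm a_{L^2(\R^n\times\s^{n-2})}$. A Fourier multiplier $\omega(D)$ acts by $\omega(D)U_a=U_{\omega(\tau\theta+D)a}$. For $a\in L^2$, dominated convergence therefore gives
\begin{equation}\label{U}
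\Pi U_a\equiv U_a,\qquad\Theta\Pi U_a\equiv U_{\zeta a}\qquad\text{as families into }L^2.
\end{equation}
We call $a$ an \emph{amplitude} if $a\in L^p_{\mathrm{loc}}(\R^n\times\s^{n-2})$ for all $p<\infty$ and
\begin{equation}\label{transport}
\zeta\cdot(D+A)\,a(\cdot,\theta)=0
\end{equation}
in the sense of distributions, for almost every $\theta$. Fix $\chi\in C_0^\infty(\R^n)$ with $\chi=1$ on $B_3$.

\begin{proposition}\label{Pcgo}
For every amplitude $a$ there is a tight family $\mathcal G:L^2(\s^{n-2})\to\mathcal Z^s$ such that $G:=J\mathcal G$ satisfies $G\equiv U_{\chi a}$ as a family into $L^2$.
\end{proposition}
\begin{proof}
\emph{Step 1: rough symbols.} Let $\alpha:=2/(2-s)$ and $\mathbb E:=L^\alpha(\R^n;L^2(\s^{n-2}))$. Write $e\in\mathbb E$ as $F\tilde e$ with $F(x):=\norm{e(x,\cdot)}_{L^2}^{1-\alpha/2}$. Then $\int F^{2/(1-s)}=\norm{\tilde e}_{L^2}^2=\norm e_{\mathbb E}^\alpha$. Since $\Pi U_e=(\Pi F)U_{\tilde e}$, the adjoint of \eqref{C1} and homogeneity give
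\begin{equation}\label{E}
\cn\big(\lambda;\Pi U_e:L^2(\s^{n-2})\to X^{s-1}\big)\le CN\big(\norm e_{\mathbb E}/\lambda\big)^\alpha.
\end{equation}
So, as families into $X^{s-1}$, $\Pi U_e$ is tight, and $\Pi U_{e_\tau}\equiv\Pi U_e$ if $e_\tau\to e$ in $\mathbb E$. Also $\Theta\Pi U_e\equiv\Pi U_{\zeta e}$, by \eqref{U} and approximation.

\emph{Step 2: approximate solutions.} Put $a^0:=\chi a$ and $a^1:=(\zeta\cdot D\chi)a$. Then
$$
\zeta\cdot(D+A)a^0=a^1=(1-\eta)a^1.
$$
By H\"older's inequality and \eqref{transport}, $Aa^j$ and $\zeta\cdot Da^j$ belong to $\mathbb E$. Let $a_\tau^j:=\varrho(\tau^{-1/4}D)a^j$, where $\varrho\in C_0^\infty(B_1)$ and $\varrho(0)=1$. Then $a^j_\tau\to a^j$ in $L^p$ for $1\le p<\infty$, while $Aa^j_\tau\to Aa^j$ and $\zeta\cdot Da_\tau^j\to\zeta\cdot Da^j$ in $\mathbb E$. For $|\xi|\le\tau^{1/4}$ we have
$$
d(\tau\theta+\xi)\le2\tau^{1/4},\quad\ell(\tau\theta+\xi)=\zeta\cdot\xi+O(\tau^{-1/2}),\quad\Theta(\tau\theta+\xi)=\zeta+O(\tau^{-3/4}).
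$$
In particular $\Pi U_{a^j_\tau}=U_{a^j_\tau}$. Estimating the errors in the Hilbert--Schmidt norm, we obtain
$$
L_0U_{a^j_\tau}\equiv\Pi U_{\zeta\cdot Da^j}\ \text{ into }X^{s-1},\qquad\Theta U_{a_\tau^0}\equiv U_{\zeta a_\tau^0}\ \text{ into }X^s.
$$
Since $\norm g_s\le C(\norm{L_0g}_{s-1}+\norm g)$, the first relation shows that $\mathcal G^0:=(U_{a^0_\tau},U_{a^1_\tau})$ is tight into $X^s\times X^s$. The second relation, \eqref{C2} and Step 1 give $\Pi K\Pi U_{a^0_\tau}\equiv\Pi U_{\zeta\cdot Aa^0}$. By Lemma \ref{Lred} and \eqref{U}, as families into $X^{s-1}$,
$$
LU_{a_\tau^0}\equiv\Pi U_{\zeta\cdot(D+A)a^0}=\Pi U_{a^1}\equiv U_{a^1}\equiv(1-\eta)U_{a^1_\tau}.
$$
Thus $\mathcal R\mathcal G^0$ is negligible.

\emph{Step 3: correction.} Let $\mathcal G$ be $\mathcal G^0$ followed by the orthogonal projection onto $\mathcal Z^s$. Let $\mathcal R^\dagger$ be the Hilbert space adjoint of $\mathcal R$, and fix $\varepsilon>0$. By Proposition \ref{Pcarl}, the spectral subspace of $\mathcal R\mathcal R^\dagger$ for the interval $[0,(2C_\varepsilon)^{-2}]$ has dimension at most $\varepsilon N$. A vector $v$ orthogonal to this subspace has the preimage $\mathcal R^\dagger(\mathcal R\mathcal R^\dagger)^{-1}v$, of norm at most $2C_\varepsilon\norm v_{s-1}$. Hence
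$$
\norm{(\mathcal G-\mathcal G^0)c}_{X^s\times X^s}\le2C_\varepsilon\norm{\mathcal R\mathcal G^0c}_{s-1}
$$
outside $\varepsilon N$ dimensions. It follows that $\cd(\lambda;\mathcal G-\mathcal G^0)\le\varepsilon$ for all $\lambda,\varepsilon>0$, that is, $\mathcal G\equiv\mathcal G^0$.
\end{proof}

To insert these solutions into $\mathcal Q$, we must multiply them by unbounded functions.

\begin{lemma}\label{Lw}
Let $F$ be supported in $B_1$, and let $a$ and $G$ be as in Proposition \ref{Pcgo}. The following hold for families into $L^2$.

\textup{(a)} If $F\in L^2$, then $\tau^{s-1}FG\equiv0$.

\textup{(b)} If $F\in L^{2/s}$, then $FG\equiv U_{Fa}$ and $F\Theta\Pi G\equiv U_{F\zeta a}$.
\end{lemma}
\begin{proof}
For any $F$ and $g$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{dom}
\norm{F\,(\kappa_\tau^{*l}*|g|)}\le C\norm{(|F|^2*\kappa_\tau^{*l})^{1/2}g}.
\end{equation}
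The weight on the right converges in $L^2$ if $F\in L^2$, and its $L^p$ norm is at most $C\norm F_{L^p}$ for $p\ge2$. Let $F_\tau$ be this weight for $l=n$.

If $(g,f)\in\mathcal Z^s$, then $g=S^ng+\sum_{l<n}S^l(g-Sg)$, and $g-Sg$ vanishes in $B_2$. By \eqref{S} and \eqref{kappa}, the sum is $O(e^{-c\tau}\norm g)$ on $B_1$. Therefore
\begin{equation}\label{star}
\norm{Fg}\le C\norm{F_\tau\Pi g}+\norm{FS^n\Pi^\perp g}+Ce^{-c\tau}\norm F\norm g.
\end{equation}
We also have
\begin{equation}\label{Sn}
\norm{FS^n}_{\HS}\le C\tau^{n/2}\norm F,\qquad\norm{FS^n}_{L^2\to L^2}\le C\norm F_{L^\infty}.
\end{equation}
By approximation, $\tau^{-1}FS^n$ is negligible on $L^2$ for $F\in L^2$. Since $\norm{\Pi^\perp g}\le C\tau^{-s}\norm g_s$, part (a) follows from \eqref{star} and \eqref{C3}.

For (b) we claim that
\begin{equation}\label{FJ}
\cd(\lambda;FJ)\le C\big(\norm F_{L^{2/s}}/\lambda\big)^{2/s}.
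\end{equation}
We may take $\lambda=1$. The first term of \eqref{star} is handled by \eqref{C1}. In the second term split $F$ at the height $c\tau^s$, with $c$ small. By \eqref{Sn}, the lower part gives an operator of norm at most $1/4$ on $X^s$. The upper part gives an operator whose squared Hilbert--Schmidt norm is at most
$$
C\tau^{n-2s}\int_{|F|>c\tau^s}|F|^2\le CN\int|F|^{2/s}.
$$
This proves \eqref{FJ}. Now (b) holds for bounded $F$, by Proposition \ref{Pcgo} and \eqref{U}. The general case follows by approximation, using \eqref{FJ}, \eqref{C1}, the tightness of $\mathcal G$ and the bound $\norm{Fa}_{L^2}\le C\norm F_{L^{2/s}}$.
\end{proof}

When $A$ is slightly better than $L^2$, the first relation in (b) extends to $F\in L^2$. This is proved in Appendix \ref{B}.

\begin{lemma}\label{Lend}
Assume that $1/2<s<1$, that $A\in L^r$ with $r>2/s$, and that the amplitude $a$ is bounded. Then $FG\equiv U_{Fa}$ for every $F\in L^2$ supported in $B_1$.
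\end{lemma}

The last ingredient turns a negligible family into a vanishing integral.

\begin{lemma}\label{Ltr}
Let $e_i,e_i'\in L^2(\R^n\times\s^{n-2})$ be finitely many functions. If $O:=\sum_iU_{e_i'}^*U_{e_i}$ is negligible, then $\sum_i\iint e_i\,\overline{e_i'}\,dx\,d\theta=0$.
\end{lemma}
\begin{proof}
The sum equals $N^{-1}\tr O$ for every $\tau$. Let $e$ be smooth and compactly supported. The kernel of $U_e^*U_e$ is bounded by $CN(1+\tau|\theta-\theta'|)^{-n}$, so $U_e$ is uniformly bounded by Schur's test. Divide the sphere into $O(\delta^{2-n}N)$ cells of diameter at most $\delta/\tau$, and let $E_0$ be the projection onto functions constant on each cell. Then $\norm{U_e(1-E_0)}_{\HS}\le C\delta N^{1/2}$.

By density, for each $\varepsilon>0$ we can thus write $O=O'+O''$, where $O'$ has norm at most $C_\varepsilon$ and rank at most $C_\varepsilon N$, and $O''$ has trace norm at most $\varepsilon N$. Let $E$ be the projection onto $(\ker O')^\perp$. Given $\delta>0$, there is an orthogonal projection $E'$ of rank $o(N)$ such that $O(1-E')$ has norm at most $\delta$. From
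$$
O=O''(1-E)+O(1-E')E+O'E'E+O''E'E
$$
we get $|\tr O|\le2\varepsilon N+\delta C_\varepsilon N+o(N)$. Let $\tau\to\infty$, then $\delta\to0$, then $\varepsilon\to0$.
\end{proof}

\subsection{Determination of the magnetic field}
We return to the two pairs of Proposition \ref{Pcore}. We apply the preceding results to $(A_1,q_1-k^2\one_{B_2})$. We also apply them to $(A_2,\bar q_2-k^2\one_{B_2})$ with $e_1$ replaced by $-e_1$. This changes $Z$, $\Theta$, $\zeta$ into $Z^*$, $\overline\Theta$, $\bar\zeta$, and leaves $X^\sigma$, $\Pi$ and $U_a$ unchanged.

For $\theta\in\s^{n-2}$ and $x^\perp$ orthogonal to $e_1$ and $\theta$, consider the oriented plane $\mathfrak p=x^\perp+\R e_1+\R\theta$. The set of these planes carries the measure $dx^\perp d\theta$. On $\mathfrak p$ we use the complex coordinate $z=t+i\theta\cdot x$, so that $\zeta\cdot D=-2\p_{\bar z}$. For almost every $\mathfrak p$ we have $A_j\in L^2(\mathfrak p)$, and the Cauchy transform
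$$
\phi_j(x,\theta):=\frac1{2\pi}\int_{\R^2}\frac{\zeta\cdot A_j(x-z_1e_1-z_2\theta)}{z_1+iz_2}\,dz_1dz_2
$$
belongs to $H^1_{\mathrm{loc}}(\mathfrak p)$ and solves $2\p_{\bar z}\phi_j=\zeta\cdot A_j$. By Trudinger's inequality \cite[Lemma 7.13]{GT}, for all finite $p$ and $\rho$ the integral of $e^{p|\phi_j|}$ over the disc $|z|<\rho$ is bounded in terms of $p$, $\rho$ and $\norm{A_j}_{L^2(\mathfrak p)}$. In particular the chain rule applies to $e^{\pm\phi_j}$.

Let $\mathcal P$ be any measurable set of planes on which $\norm{A_1}_{L^2(\mathfrak p)}+\norm{A_2}_{L^2(\mathfrak p)}$ is bounded. We view $\one_{\mathcal P}$ as a function of $(x,\theta)$, constant on each plane. Then
\begin{equation}\label{amp}
a_1:=\one_{\mathcal P}\,e^{\phi_1},\qquad a_2:=\one_{\mathcal P}\,e^{-\bar\phi_2}
\end{equation}
are amplitudes: $\zeta\cdot(D+A_1)a_1=0$ and $\bar\zeta\cdot(D+A_2)a_2=0$. Let $G_1$ and $G_2$ be given by Proposition \ref{Pcgo}. For all $c_1,c_2\in L^2(\s^{n-2})$, the functions
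\begin{equation}\label{u12}
u_1=e^{\tau t}G_1c_1,\qquad u_2=e^{-\tau t}G_2c_2
\end{equation}
solve \eqref{sols}.

\subsubsection*{End of the proof for the magnetic field}
Take $s=1/2$. Let $S_1,S_2$ be the operators $S$ of the two constructions, and put $\mathcal D_1:=\tau^{-1}(Z+A_1)S_1$ and $\mathcal D_2:=\tau^{-1}(Z^*+A_2)S_2$. The identity $\tau^{-1}\mathcal Q(u_1,u_2)=0$ reads
\begin{equation}\label{opid}
(\tilde AG_2)^*\cdot\mathcal D_1G_1+(\mathcal D_2G_2)^*\cdot\tilde AG_1+\tau^{-1}(|\tilde q|^{1/2}G_2)^*\,\frac{\tilde q}{|\tilde q|^{1/2}}\,G_1=0,
\end{equation}
with the convention $0/0=0$. The last term is negligible by Lemma \ref{Lw}(a). Write $\tilde A=FF'$ with $F:=|\tilde A|^{1/2}$, so that $F,F'\in L^4$. The first term of \eqref{opid} equals
$$
(\tau^{-1/2}\tilde AG_2)^*\cdot\tau^{1/2}(\mathcal D_1-\Theta\Pi)G_1+(F'G_2)^*\cdot F\Theta\Pi G_1.
$$
By Lemmas \ref{Lred}(b) and \ref{Lw}, it is equivalent to $U_{F'a_2}^*\cdot U_{F\zeta a_1}$. In the same way, the second term is equivalent to $U^*_{F\bar\zeta a_2}\cdot U_{F'a_1}$. Lemma \ref{Ltr} gives $2\iint\zeta\cdot\tilde A\,a_1\bar a_2\,dx\,d\theta=0$. As $\mathcal P$ is arbitrary,
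$$
\int_{\mathfrak p}\zeta\cdot\tilde A\;e^{\phi_1-\phi_2}=0\qquad\text{for almost every }\mathfrak p.
$$
We remove the exponential by the argument of Eskin and Ralston \cite{ER}. The integrand is $2\p_{\bar z}e^{\phi_1-\phi_2}$, and for large $|z|$,
$$
e^{\phi_1-\phi_2}=1+\frac1{2\pi z}\int_{\mathfrak p}\zeta\cdot\tilde A+O(|z|^{-2}).
$$
Stokes' formula on large discs gives $\int_{\mathfrak p}\zeta\cdot\tilde A=0$. Taking imaginary parts, we get $\int_{\mathfrak p}e_1\cdot\tilde A=0$ for almost every $\mathfrak p$.

The Fourier transform of $e_1\cdot\tilde A$ is continuous, so it vanishes on $\{e_1,\theta\}^\perp$ for every $\theta$. Since $n\ge3$, it vanishes on $e_1^\perp$. The unit vector $e_1$ is arbitrary, so the Fourier transform of $\tilde A$ is parallel to $\xi$ at every $\xi\ne0$. This means that $\curl\tilde A=0$.

\subsection{Determination of the electric potential}
We now have $\tilde A=\nabla\psi$, where $\psi\in H^1$ is real and compactly supported in $B_1$. Multiplication by $e^{i\psi}$ preserves $H^1\cap L^\infty$, and $D_{A_2}(e^{i\psi}u)=e^{i\psi}D_{A_1}u$. So it maps solutions for $(A_1,\bar q_2)$ to solutions for $(A_2,\bar q_2)$ without changing them near $\p B_1$. By \eqref{green}, the hypothesis of Proposition \ref{Pcore} still holds when $A_2$ is replaced by $A_1$. We may therefore assume that $A_2=A_1$. Then $a_1\bar a_2=\one_{\mathcal P}$ in \eqref{amp}.

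\subsubsection*{End of the proof for the electric potential}
Write $\tilde q=F_1\overline{F_2}$ with $|F_1|=|F_2|=|\tilde q|^{1/2}$. For the solutions \eqref{u12}, the identity $\mathcal Q=0$ reads
$$
(F_2G_2)^*F_1G_1=0.
$$
If $\tilde q\in L^p$ with $1<p<\infty$, take $s=1/p$. Then $F_j\in L^{2/s}$, and $F_jG_j\equiv U_{F_ja_j}$ by Lemma \ref{Lw}(b).

If instead $A_1\in L^r$ with $r>2$, take $s\in(1/2,1)$ with $2/s<r$, and use only sets $\mathcal P$ on which $\norm{A_1}_{L^r(\mathfrak p)}$ is bounded. The amplitudes \eqref{amp} are then bounded, by H\"older's inequality. So $F_jG_j\equiv U_{F_ja_j}$ by Lemma \ref{Lend}.

In both cases Lemma \ref{Ltr} gives $\iint\tilde q\,\one_{\mathcal P}\,dx\,d\theta=0$. Hence $\int_{\mathfrak p}\tilde q=0$ for almost every $\mathfrak p$. As before, the Fourier transform of $\tilde q$ vanishes on $e_1^\perp$ for every $e_1$, so $\tilde q=0$. Proposition \ref{Pcore} and Theorem \ref{T1} are proved.

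\section{Uniqueness analysis for far field and boundary data}\label{S4}
\subsubsection*{Proof of Theorem \ref{T2}}
By the Funk--Hecke formula, $\int_{\s^{n-1}}e^{ikx\cdot\omega}Y(\omega)\,d\omega$ is a nonzero multiple of $v_Y$. Hence the radiating solutions $\mathcal M_{A_j,q_j}v_Y$, $j=1,2$, have the same far field, and they coincide by Rellich's lemma. Lemma \ref{Lorth} and Proposition \ref{Pcore} conclude the proof.

\subsubsection*{Proof of Theorem \ref{T3}}
Let $V_{j,0}$ be the closure of $C_0^\infty(\Omega)$ in $V_j:=V_{A_j,q_j}$, and put
$$
h_j(u,v):=\int_\Omega\big(D_{A_j}u\cdot\overline{D_{A_j}v}+(q_j-k^2)u\bar v\big)\,dx.
$$
As in Proposition \ref{Pdir}, $V_{j,0}$ is compactly embedded in $L^2$. Since $k^2$ is not an eigenvalue, for each $f\in V_j$ there is a unique $u_j^f\in f+V_{j,0}$ such that $h_j(u^f_j,\cdot)$ vanishes on $V_{j,0}$, and it depends continuously on $f$. The Dirichlet to Neumann map is the form
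$$
\Lambda_{A_j,q_j}(f,f'):=h_j(u_j^f,f'),\qquad f,f'\in C_0^\infty(\R^n).
$$
The mollifications of a compactly supported function in $H^1\cap L^\infty$ converge in both $V_1$ and $V_2$. So the equality of the two forms extends to such functions.

Let $u_1,u_2$ solve \eqref{sols}, and let $f,f'$ be their products with a cutoff in $C_0^\infty(B_2)$ that equals $1$ on $B_1$. Then $u_1^f=f$. Moreover $h_2(u_2^f-f,f')=0$, by the equation for $u_2$. Therefore
$$
h_1(f,f')=\Lambda_{A_1,q_1}(f,f')=\Lambda_{A_2,q_2}(f,f')=h_2(f,f').
$$
This says that $\mathcal Q(u_1,u_2)=0$, and Proposition \ref{Pcore} applies.

\section{Optimality of the exponents}\label{S5}
Greenleaf, Lassas and Uhlmann \cite{GLU} observed that a potential which blows up fast enough at a closed surface hides the interior. To come down to the weak spaces, we replace such a barrier by a cloud of small scatterers, in the manner of Cioranescu and Murat \cite{CM}.

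\subsubsection*{Proof of Theorem \ref{T4}}
Fix $A_0\in C_0^\infty(B_1,\R^n)$ with $\curl A_0\ne0$. Let $Q_1,Q_2,\dots$ be the Whitney cubes of $\{|x|>1/2\}$ that are contained in $B_{3/4}$, and let $\delta_i$ be the side of $Q_i$. Divide $Q_i$ into $m_i^n$ cubes of side $l_i:=\delta_i/m_i$, and define $\rho_i$ by
$$
\rho_i^{n-2}=l_i^n\delta_i^{-2},\qquad\text{so that}\quad\rho_i/l_i=m_i^{-2/(n-2)}.
$$
Choose the $m_i$ so large that $\rho_i\le l_i/4$ and $\rho_{i+1}\le\rho_i/2$. On a small cube $Q\subset Q_i$ with center $x_Q$, put $A_*(x):=\rho_i^{-1}A_0((x-x_Q)/\rho_i)$. Put $A_*:=0$ elsewhere, and $q_*:=|A_*|^2$.

The support of $A_*$ meets $Q_i$ in a set of measure at most $Cm_i^n\rho_i^n=C\rho_i^2\delta_i^{n-2}$. Hence
$$
\big|\{|A_*|>\lambda\}\big|\le C\sum_{\rho_i<C/\lambda}\rho_i^2\le C\lambda^{-2},
$$
which shows that $A_*\in L^{2,\infty}$ and $q_*\in L^{1,\infty}$.

Let $(A,q)$ be either of the two pairs in the theorem. The maximal domain $V$ of \eqref{form} consists of all $u\in L^2$ such that $Au\in L^1_{\mathrm{loc}}$, $D_Au\in L^2$ and $q^{1/2}u\in L^2$. It is dense in $L^2$. Its elements belong to $W^{1,1}_{\mathrm{loc}}$ and satisfy $|\nabla|u||\le|D_Au|$. The form is closed, because $V$ embeds in $L^{2n/(n-2)}$ and $A\in L^{2n/(n+2)}$.

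Let $u\in V$ and $e(u):=|D_Au|^2+q|u|^2$. The lowest Neumann eigenvalues of $(D+A_0)^2$ and of $-\Delta+|A_0|^2$ in $B_1$ are positive. By scaling, on the ball $B_Q$ of center $x_Q$ and radius $\rho_i$,
$$
\rho_i^{-2}\int_{B_Q}|u|^2\le C\int_Qe(u).
$$
Let $\mu_Q$ be the mean of $|u|$ over $Q$. The H\"older and Sobolev--Poincar\'e inequalities give
$$
\delta_i^{-2}l_i^n\mu_Q^2=\rho_i^{n-2}\mu_Q^2\le C\rho_i^{-2}\int_{B_Q}|u|^2+C\big\||u|-\mu_Q\big\|_{L^{2n/(n-2)}(Q)}^2\le C\int_Qe(u).
$$
With Poincar\'e's inequality we obtain $\delta_i^{-2}\int_Q|u|^2\le C\int_Qe(u)$. Summing over the cubes, we see that $|u|/(|x|-1/2)$ is square integrable in $\{|x|>1/2\}$. Therefore $u$ has zero trace on the sphere $|x|=1/2$, and multiplication by $\one_{|x|>1/2}$ preserves $V$ and commutes with $D_A$. The form is thus the orthogonal sum of an interior and an exterior form. The exterior form and its domain do not involve $(A',q')$, which proves the theorem.

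\appendix
\section{Proof of Lemma \ref{Lred}}\label{A}
Put
$$
W:=|A|^2+|q|\in L^1,\qquad W_\tau:=W*\kappa_\tau,\qquad T:=S-S_0,
$$
$$
\mathcal B:=\frac1{2\tau}\,\Pi S_0(Z\cdot A+A\cdot Z)S_0\Pi.
$$
The functions $W_\tau^{1/2}$ converge in $L^2$. So by \eqref{C3}, the family
$$
I_\sigma:=\tau^{\sigma-1}W_\tau^{1/2}\Pi:X^\sigma\to L^2
$$
is negligible for $0<\sigma<1$.

\begin{lemma}\label{LT}
For $g\in L^2\cap L^\infty$ we have
\begin{equation}\label{T1e}
\norm{\nabla Tg}+\tau\norm{Tg}+\tau\norm{T^*g}\le C\norm{W_\tau^{1/2}g}.
\end{equation}
For $g,g'\in\Pi L^2$ we have
\begin{equation}\label{T2e}
|\seq{(\tau T+\mathcal B)g,g'}|\le C\tau^{-1}\norm{W_\tau^{1/2}g}\,\norm{W_\tau^{1/2}g'}.
\end{equation}
Moreover, $T:L^2\to L^2$ is negligible.
\end{lemma}
\begin{proof}
Let $u:=Sg$, $u_0:=S_0g$, $w:=u-u_0$ and $\Gamma:=\norm{W_\tau^{1/2}g}$. The kernels of $S$, $S_0$ and $\tau^{-1}ZS_0$ are bounded by $C\kappa_\tau$. So $u,u_0,w\in H^1\cap L^\infty$, and by \eqref{dom},
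\begin{equation}\label{WG}
\big\|W^{1/2}\big(|u|+|w|+\tau^{-1}|Zu_0|\big)\big\|\le C\Gamma.
\end{equation}
Subtracting the equations for $u$ and $u_0$, we get for all $v\in H^1\cap L^\infty$
\begin{multline}\label{weq}
\seq{Zw,Z^*v}+2\tau^2\seq{w,v}=-\seq{Au_0,Z^*v}-\seq{Zu_0,Av}\\
-\seq{Aw,Z^*v}-\seq{Zw,Av}-\int(|A|^2+q)u\bar v.
\end{multline}
Take $v=w$. The real part of the left hand side is $Y^2:=\norm{\nabla w}^2+\tau^2\norm w^2$. By \eqref{WG}, the right hand side is at most $C(\Gamma Y+\Gamma^2)$; here we bound $|\seq{Zu_0,Aw}|$ by $\norm{A\cdot Zu_0}\norm w$. Hence $Y\le C\Gamma$. The operator $T^*$ is the operator $T$ for $(A,\bar q)$ and $-e_1$, so \eqref{T1e} is proved.

Next take $v=S_0^*g'$, and put $\Gamma':=\norm{W_\tau^{1/2}g'}$. The left hand side of \eqref{weq} is $2\tau^2\seq{Tg,g'}$, and the first two terms on the right add up to $-2\tau\seq{\mathcal Bg,g'}$. The other three terms are bounded by
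$$
\norm w\norm{A\cdot Z^*v}+\norm{Zw}\norm{Av}+\norm{W^{1/2}u}\norm{W^{1/2}v}\le C\Gamma\Gamma'.
$$
This gives \eqref{T2e}.

Finally, let $\delta>0$ and $\mathcal O_\tau:=\{W_\tau>\delta^2\tau^2\}$. Since $W_\tau$ converges in $L^1$, we have $|\mathcal O_\tau|=o(\tau^{-2})$. By \eqref{T1e}, $T(1-\one_{\mathcal O_\tau})$ has norm $O(\delta)$. The kernel of $T\one_{\mathcal O_\tau}$ is bounded by $C\kappa_\tau(x-x')\one_{\mathcal O_\tau}(x')$. Its part with $|x-x'|\le\delta/\tau$ defines an operator of norm $O(\delta)$. The rest has squared Hilbert--Schmidt norm at most $C_\delta\tau^n|\mathcal O_\tau|=o(N)$. Hence $T$ is negligible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lred}]
We have $L=L_0-\tau T$. We first show that $\tau T+\mathcal B:X^s\to X^{s-1}$ is negligible, by considering its four blocks with respect to $\Pi$. On the range of $\Pi^\perp$ we have $\norm g_\sigma\asymp\tau^\sigma\norm g$. So $\tau\Pi^\perp T\Pi^\perp$ is negligible, because $T$ is negligible on $L^2$. By \eqref{T1e},
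$$
\norm{\tau\Pi^\perp T\Pi g}_{s-1}\le C\norm{I_sg},\qquad\norm{\tau\Pi^\perp T^*\Pi g'}_{-s}\le C\norm{I_{1-s}g'},
$$
which takes care of the two off-diagonal blocks. By \eqref{T2e}, the form of the last block is bounded by $C\norm{I_sg}\norm{I_{1-s}g'}$. This block is therefore the product of $I_{1-s}^*$, a uniformly bounded operator and $I_s$, and it is negligible.

It remains to compare $\mathcal B$ with $\Pi K\Pi$. On the set $d\le\tau/2$ the symbols satisfy
\begin{equation}\label{symb}
S_0=1+O(d/\tau),\qquad\tau^{-1}ZS_0=\Theta+O(d/\tau).
\end{equation}
So $\mathcal B-\Pi K\Pi$ is a finite sum of terms $\omega_1\Pi F\Pi\omega_2$, where $F$ is a component of $A$ and $\omega_1,\omega_2$ are bounded multipliers, one of which is $O(d/\tau)$. If it is $\omega_1$, then $\omega_1\Pi:L^2\to X^{s-1}$ has norm $O(\tau^{s-1})$, and the term is negligible by \eqref{C3}. If it is $\omega_2$, the same argument applies to the adjoint, with $1-s$ in place of $s$. This proves (a).

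For (b), write
$$
(Z+A)S-\tau\Theta\Pi=(Z+A)S\Pi^\perp+(ZS_0-\tau\Theta)\Pi+ZT\Pi+AS\Pi.
$$
By \eqref{S} and \eqref{symb}, the first two terms have norm $O(\tau^{1-s})$ from $X^s$ to $L^2$. By \eqref{T1e} and \eqref{WG}, the last two terms, applied to $g$, have norm at most $C\tau^{1-s}\norm{I_sg}$.
\end{proof}

\section{Proof of Lemma \ref{Lend}}\label{B}
We keep the notation of Appendix \ref{A}, and we may assume that $r<\infty$. We shall prove that for each $\varepsilon>0$ there is $C_\varepsilon$ such that
\begin{equation}\label{goal}
\cd(C_\varepsilon\norm F;FJ)\le2\varepsilon
\end{equation}
for all nonzero $F\in L^2$ supported in $B_1$. Since $\norm{Fa}_{L^2}\le C\norm F$ and $\mathcal G$ is tight, the lemma then follows by approximation from the case of bounded $F$.

Let $(g,f)\in\mathcal Z^s$, so that $L_0g=(1-\eta)f+\tau Tg$, and write $\norm{(g,f)}$ for its norm in $\mathcal Z^s$. Put $\Pi_0:=\one_{d\le2}$ and $Q:=(\Pi-\Pi_0)/\ell$. By \eqref{ell}, $Q=O(1/d)$. We have $\Pi g=g^\flat+g^\sharp$, where
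$$
g^\flat:=\Pi_0g+Q(1-\eta)f-Q\mathcal Bg,\qquad g^\sharp:=Q(\tau T+\mathcal B)g.
$$

\emph{Step 1: a pointwise bound for $g^\flat$.} We claim that, outside $\varepsilon N$ dimensions,
\begin{equation}\label{flat}
\norm{g^\flat}_{L^\infty}\le C_\varepsilon N^{1/2}\norm{(g,f)}.
\end{equation}
For the first two terms of $g^\flat$, this follows from the Cauchy--Schwarz inequality and $\int_{d\le\tau/2}d^{-2-2s}d\xi\le CN$. The third term is a finite sum of terms $Q\omega(A_iv)$. Here $A_i$ is a component of $A$, and $v\in\Pi L^2$ depends linearly on $g$, with $\norm v_s\le C\norm g_s$. By \eqref{symb}, $\omega=\omega_0(\xi')+O(d/\tau)$ with $\omega_0$ bounded. By \eqref{ell},
$$
Q\omega=\omega'+\sum_{\mu=1,2,4,\dots}Q_\mu,\qquad Q_\mu:=\frac{\omega_0\,\Pi'\,\one_{\mu\le|b|<2\mu}}{b-i\xi_1},\qquad\int|\omega'|^2d\xi\le CN.
$$
Indeed, $\omega'$ is supported in $|\xi'|\le2\tau$. It is $O(1/d)$ on the sets $\{|b|<1\}$, $\{d\le2\}$ and $\{d>\tau/2\}$, and it is $O(1/\tau)$ elsewhere. Thus $\norm{\omega'(A_iv)}_{L^\infty}\le CN^{1/2}\norm{A_iv}$, and this is controlled by \eqref{C1} because $A\in L^{2/s}$.

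For fixed $\xi'$, the operator $Q_\mu$ is a convolution in $t$ whose kernel is $O(e^{-\mu|t|})$. The relevant $\xi'$ form a set of measure at most $CN\mu$. Hence, for any function $H$,
$$
|Q_\mu H(t,y)|\le C(N\mu)^{1/2}\int e^{-\mu|t-t'|}\norm{H(t',\cdot)}_{L^2}\,dt',
$$
and therefore
$$
\norm{Q_\mu H}_{L^\infty}\le CN^{1/2}\min\Big(\norm H,\ \mu^{-1/2}\sup_t\norm{H(t,\cdot)}_{L^2}\Big).
$$
Write $A_i=A_\mu'+A_\mu''$ with $A'_\mu:=A_i\one_{|A_i|\le\mu^{1/4}}$. Since $s>1/2$, we have $\sup_t\norm{v(t,\cdot)}_{L^2}\le C\norm v_s$. So
$$
\norm{Q_\mu(A_iv)}_{L^\infty}\le CN^{1/2}\big(\mu^{-1/4}\norm v_s+\norm{A_\mu''v}\big).
$$
We have $\int|A''_\mu|^{2/s}\le C\mu^{-\vartheta}$ with $\vartheta:=(r-2/s)/4>0$. By \eqref{C1}, the bound $\norm{A_\mu''v}\le\lambda\mu^{-s\vartheta/4}\norm v_s$ holds outside $CN\lambda^{-2/s}\mu^{-\vartheta/2}$ dimensions. Summing over $\mu$ and taking $\lambda$ large proves \eqref{flat}.

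Let $F_\tau$ be any family in $L^2$. On the subspace where \eqref{flat} holds, the map $(g,f)\mapsto F_\tau g^\flat$ has Hilbert--Schmidt norm at most $C_\varepsilon N^{1/2}\norm{F_\tau}$. With a new $C_\varepsilon$, it follows that
\begin{equation}\label{flat2}
\norm{F_\tau g^\flat}\le C_\varepsilon\norm{F_\tau}\norm{(g,f)}\qquad\text{outside $2\varepsilon N$ dimensions.}
\end{equation}

\emph{Step 2: the remaining terms are negligible.} Put $Y(g):=\norm{W_\tau^{1/2}\Pi g}+\tau\norm{\Pi^\perp g}$. By \eqref{T2e} and the bound for $T^*$ in \eqref{T1e},
$$
|\seq{(\tau T+\mathcal B)g,g'}|\le C\tau^{-1}Y(g)\norm{W_\tau^{1/2}g'},\qquad g'\in\Pi L^2.
$$
By the Riesz representation theorem there is a linear map $\mathcal C$ such that
$$
g^\sharp=\tau^{-1}Q\,(W_\tau^{1/2}\Pi)^*\mathcal Cg,\qquad\norm{\mathcal Cg}\le CY(g).
$$
Let $F_\tau$ converge in $L^2$. The operator $Q:X^{-1/2}\to X^{1/2}$ is uniformly bounded, so $\tau^{-1}F_\tau Q(W_\tau^{1/2}\Pi)^*$ is negligible on $L^2$ by \eqref{C3}. Hence, for every $\delta>0$,
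\begin{equation}\label{sharp}
\norm{F_\tau g^\sharp}\le\delta\,Y(g)\qquad\text{outside $o(N)$ dimensions.}
\end{equation}
On the other hand, the equation for $g$, \eqref{ell} and \eqref{T1e} give
$$
\tau\norm{\Pi^\perp g}\le C\big(\norm f+\norm{W_\tau^{1/2}\Pi g}+\tau\norm{T\Pi^\perp g}\big).
$$
As $T$ is negligible, the last term can be absorbed outside $o(N)$ dimensions. We now use \eqref{sharp} with $F_\tau=W_\tau^{1/2}$ and $\delta$ small. This gives
$$
Y(g)\le C\big(\norm f+\norm{W_\tau^{1/2}g^\flat}\big)\qquad\text{outside $o(N)$ dimensions.}
$$
By \eqref{flat2}, the family $(g,f)\mapsto(W_\tau^{1/2}\Pi g,\ \tau\Pi^\perp g)$ is therefore tight.

We finally return to \eqref{star}, with the weight $F_\tau$ defined there. The map $(g,f)\mapsto F_\tau g^\sharp$ is negligible by \eqref{sharp}. The map $(g,f)\mapsto(\tau^{-1}FS^n)(\tau\Pi^\perp g)$ is the product of a negligible and a tight family, so it is negligible. The last term of \eqref{star} is exponentially small. Only $F_\tau g^\flat$ remains, and \eqref{flat2} yields \eqref{goal}. \qed

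\end{document}
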